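\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\SK}{SK}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cO}{\mathcal{O}}

\title{The congruence theorem and $\SK_1$ of wildly ramified division algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the tameness hypothesis cannot be removed from Platonov's
congruence theorem: in residue characteristic $p$, the theorem is valid for
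all Henselian division algebras of index $d$ if and only if $p^2$ does not
divide $d$. For a family of wildly ramified algebras of degree $p^n$, in equal
and in mixed characteristic, we determine all the quotients of the congruence
filtration of $\SK_1$. Vector spaces over the residue field occur among them.
It follows that a simply connected group over a finitely generated field can
have an infinite defect of weak approximation at a single discrete valuation.

\medskip\noindent
\textsc{Classification (MSC 2020):} 19B99, 16K20, 16W60, 20G15
\end{abstract}

\tableofcontents
\bigskip

The reduced Whitehead group of a central division algebra $D$ over a field $F$
is $\SK_1(D)=\SL_1(D)/[D^\times,D^\times]$, where $\SL_1(D)$ is the kernel of
the reduced norm. Wang \cite{Wang} proved that it vanishes when the index of
$D$ is squarefree, and Platonov \cite{Pl1} found the first nonzero examples by
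means of valuations. Suppose that $F$ is Henselian, let $M_D$ be the maximal
ideal of the valuation ring of $D$, and put
\[
 C(D)=\text{the image of }\SL_1(D)\cap(1+M_D)\text{ in }\SK_1(D).
\]
Platonov's method rests on the \emph{congruence theorem}, the assertion that
$C(D)=0$, which moves the computation of $\SK_1(D)$ to the residue algebra.
The theorem is known whenever $D$ is tame, that is, split by a tamely ramified
extension; see Platonov \cite{Pl1}, Ershov \cite{Er}, and Hazrat and Wadsworth
\cite{HW}. It is what allows the last two authors to identify $\SK_1(D)$ with
$\SK_1$ of the associated graded algebra (see also \cite[Chapter~11]{TW}).
Outside the tame case one has cohomological tools, such as Rost's theorem on
biquaternion algebras \cite[\S17]{KMRT} and the invariants of Wouters
\cite{Wo}. As far as we know, however, it has remained undecided whether the
congruence theorem holds for wild algebras. We show that it does not, and we
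compute what takes its place for a family of algebras whose graded algebra is
commutative.

Here are the statements. Let $F$ be complete for a discrete valuation $v$ with
value group $\Z$, uniformizer $\pi$, and residue field $k$ of characteristic
$p>0$. Fix integers $n,e\geq1$, and assume that $F$ contains an element $\zeta$
with
\begin{equation}\label{zeta}
 1+\zeta+\dots+\zeta^{p-1}=0,\qquad v(\zeta-1)>n(p-1)e.
\end{equation}
In characteristic $p$ this is no restriction, and $\zeta=1$. In characteristic
$0$ it says that $F$ is a sufficiently ramified extension of $\Q_p(\mu_p)$.
Let $a_1,b_1,\dots,a_n,b_n$ be units whose residues are $p$-independent, so
that the field
\[
 E=k\bigl(\overline a_1^{1/p},\overline b_1^{1/p},\dots,
          \overline a_n^{1/p},\overline b_n^{1/p}\bigr)
\]
has degree $p^{2n}$ over $k$. Let $D$ be the tensor product over $F$ of the $n$
algebras with generators $x_i,y_i$ and relations
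\begin{equation}\label{relations}
 x_i^p=a_i,\qquad y_i^p=b_i,\qquad y_ix_i-\zeta x_iy_i=\pi^e .
\end{equation}
It is a central division algebra of degree $p^n$ with residue algebra $E$. We
call $e$ its \emph{depth}.

\medskip
1) (Main result) Let $\SK_1^m(D)$ be the image of $\SL_1(D)\cap(1+M_D^m)$ in
$\SK_1(D)$, and put
\[
 c=\frac{n(p-1)}{p^n-1}\,e .
\]
Then $\SK_1^1(D)=\SK_1(D)$ and $\SK_1^{e+1}(D)=0$. If $n\geq2$, then
$c\leq 2e/3$ and
\begin{equation}\label{main}
 \frac{\SK_1^m(D)}{\SK_1^{m+1}(D)}\simeq
 \begin{cases}
  0&\text{if }1\leq m<c,\\
  \{z\in E\mid z^{p^n}+T(z)=0\}&\text{if }m=c,\\
  \ker T&\text{if }c<m<e,\\
  (\ker T)/B&\text{if }m=e.
 \end{cases}
\end{equation}
Here $T\colon E\to k$ is an explicit nonzero linear form and $B$ is a subgroup
with explicit generators; both are defined in \S\ref{bracket}. Thus every
integer strictly between $c$ and $e$ contributes to $C(D)$ a $k$-vector space
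of dimension $p^{2n}-1$.

\medskip
2) The congruence theorem holds for all division algebras of index $d$ over
Henselian fields of residue characteristic $p$ if and only if $p^2\nmid d$.
When $p^2\mid d$, the cardinality of $C(D)$ is unbounded, already over complete
discretely valued fields, and both in characteristic $0$ and in
characteristic~$p$.

\medskip
3) In every characteristic there are a finitely generated field $L$, a discrete
valuation $v$ of $L$ and a central division $L$-algebra $A$ such that, for
$G=\SL_r(A)$ with any $r\geq1$, the closure of $G(L)$ in $G(L_v)$ has infinite
index. The use of $\SK_1$ as an obstruction to weak approximation is due to
Platonov \cite{Pl2}.

\medskip
Two small cases can be checked by hand.

\begin{example}
Take $F=k((\pi))$ with $p=2$, $n=2$ and $e=4$. The valuation ring of $D$ is
commutative modulo $\pi^4$, so every commutator is $\equiv1\bmod\pi^4$. Put
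$\delta_i=a_ib_i$ and $\theta=x_1y_1x_2y_2$. From
$(x_iy_i)^2=\pi^4x_iy_i+\delta_i$ one gets
\[
 \Nrd(1+t\theta)=1+\pi^8t+\pi^8(\delta_1+\delta_2)t^2
   +\pi^8\delta_1\delta_2t^3+\delta_1^2\delta_2^2t^4 .
\]
Given $\lambda\in k$, Hensel's lemma provides $t\in\pi^4k[[\pi]]$ for which
this equals $1+\lambda^4\pi^{12}=\Nrd(1+\lambda\pi^3)$. The elements
$(1+\lambda\pi^3)(1+t\theta)^{-1}$ have reduced norm $1$ and are pairwise
incongruent modulo $\pi^4$. Hence $C(D)$ is infinite. By \eqref{main}, it maps
onto $k^{15}$.
\end{example}

\begin{example}
In characteristic $0$, roots of unity give a shorter counterexample, although
they account only for a finite subgroup. Suppose that $F$ contains a primitive
$p^2$-th root of unity $\xi$. Put $\zeta=\xi^p$, disregard the inequality in
\eqref{zeta}, and replace $\pi^e$ by $0$ in \eqref{relations}, with $n=2$. We
obtain a product of two symbol algebras. It is a division algebra whose
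valuation ring is commutative modulo $\zeta-1$. Since $\Nrd(\xi)=1$ and
$0<v(\xi-1)<v(\zeta-1)$, the class of $\xi$ is a nonzero element of $C(D)$.
The same element is familiar from the tame totally ramified case
\cite{HW}, where it is not a principal unit.
\end{example}

The reason for \eqref{main} is a gap between two thresholds. Commutators are
governed by an alternating bracket on $E$ and begin at level $e$, while
elements of reduced norm $1$ begin at level $c$. The bracket is the usual
Poisson bracket of an almost commutative algebra. For $p=2$, the factors of
$D$ are the Clifford algebras of the forms $a_iX^2+\pi^eXY+b_iY^2$, and the
bracket extends the shifted alternating form that Verstraete \cite{Ve} attaches
to a quadratic space with a norm of depth $e$; the word ``depth'' is taken from
there. We do not compute $\SK_1$ for wild algebras outside the family
\eqref{relations}.

Section~\ref{sec1} constructs $D$ and its bracket. Section~\ref{sec2} contains
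the main estimate, which concerns the reduced characteristic polynomial.
Statement 1) is proved in Section~\ref{sec3} (Theorem~\ref{filtration}), and
statements 2) and 3) in Section~\ref{sec4} (Theorems~\ref{indices}
and~\ref{approx}).

\section{Division algebras of positive depth}\label{sec1}

In Sections~\ref{sec1} to~\ref{sec3} we keep the notation of \eqref{zeta} and
\eqref{relations}. We write $\cO$ for the valuation ring of $F$ and put
\[
 N=p^n,\qquad q=n(p-1),\qquad\text{so that}\quad c=\frac{qe}{N-1}.
\]
Since $c/e=n/(1+p+\dots+p^{n-1})\leq n/(2^n-1)$, we always have $c\leq e$, and
$c\leq2e/3$ if $n\geq2$.

\subsection{Construction}\label{construction}

Let $R$ be a commutative ring containing elements $\zeta,h,a,b$ with
$1+\zeta+\dots+\zeta^{p-1}=0$. The algebra
$R\langle x,y\rangle/(yx-\zeta xy-h)$ is an Ore extension of $R[x]$, with basis
$(x^iy^j)_{i,j\geq0}$. By induction,
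\[
 yx^j=\zeta^jx^jy+(1+\dots+\zeta^{j-1})hx^{j-1},\qquad
 y^jx=\zeta^jxy^j+(1+\dots+\zeta^{j-1})hy^{j-1}.
\]
Hence $x^p$ and $y^p$ are central, and the quotient by $x^p-a$ and $y^p-b$ is
free of rank $p^2$. A tensor product of $n$ such quotients is free of rank
$N^2$ on the \emph{standard monomials} $\prod_ix_i^{r_i}y_i^{s_i}$,
$0\leq r_i,s_i<p$. Let $\Lambda$ be the $\cO$-algebra obtained in this way from
\eqref{relations}, so that $D=\Lambda\otimes_{\cO}F$.

Since $\overline\zeta=1$, we have $\Lambda/\pi\Lambda=E$, which is a field.
By Nakayama's lemma every element of $\Lambda\setminus\pi\Lambda$ is a unit.
Therefore $D$ is a division algebra, its valuation ring is $\Lambda$, its
maximal ideal is $M_D=\pi\Lambda$, and
\begin{equation}\label{units}
 D^\times=\pi^{\Z}\times\Lambda^\times .
\end{equation}

\subsection{The residue bracket}\label{bracket}

We have $y_ix_i-x_iy_i=\pi^e+(\zeta-1)x_iy_i$ with $v(\zeta-1)>e$. Thus
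$\Lambda/\pi^e\Lambda$ is commutative, and we may define
\[
 \{\overline f,\overline g\}=\overline{\pi^{-e}(fg-gf)}\in E
 \qquad(f,g\in\Lambda).
\]
The right side depends only on $\overline f$ and $\overline g$, and is a
$k$-linear derivation in each of them. Evaluating on generators, we find
\begin{equation}\label{partials}
 \{\overline y_i,\,\cdot\,\}=\frac{\partial}{\partial\overline x_i},\qquad
 \{\overline x_i,\,\cdot\,\}=-\frac{\partial}{\partial\overline y_i}.
\end{equation}
For $z\in E$, let $T(z)$ be $(-1)^n$ times the coefficient of
$\prod_i\overline x_i^{\,p-1}\overline y_i^{\,p-1}$ in the expansion of $z$ in
standard monomials. Let $B$ be the additive subgroup of $E$ generated by the
elements $\{f,g\}/fg$ with $f,g\in E^\times$. Finally, let $g_1,\dots,g_{2n}$
denote the units $x_1,y_1,\dots,x_n,y_n$.

\begin{proposition}\label{basic}
\begin{enumerate}
\item The algebra $D$ is a central division $F$-algebra of degree $N$.
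\item For $z\in\Lambda$, the residue of $\Nrd(z)$ is $\overline z^N$.
\item Every element of $\ker T$ has the form
$\sum_{j=1}^{2n}\{\overline g_j,z_j\}/\overline g_j$ with $z_j\in E$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $Z$ be the centre of $\Lambda$. By \eqref{partials}, the residue of an
element of $Z$ is killed by all partial derivatives, so it lies in $k$. Hence
$Z=\cO+\pi Z$, and $Z=\cO$ by Nakayama's lemma.

(2) The determinant of left multiplication by $z$ on $\Lambda$ is $\Nrd(z)^N$.
Its residue is the norm of $\overline z$ in the purely inseparable extension
$E/k$, namely $\overline z^{N^2}$. Now use that $N$-th roots are unique in $E$.

(3) A standard monomial with some exponent less than $p-1$ is a partial
derivative. These monomials span $\ker T$, so every element of $\ker T$ has the
form $\sum_j\{\overline g_j,w_j\}$ by \eqref{partials}. Take
$z_j=\overline g_jw_j$.
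\end{proof}

\section{The reduced characteristic polynomial}\label{sec2}

For $z\in D$, write $\Nrd(1+tz)=\sum_{j=0}^Ns_j(z)t^j$. We shall see that on
$\Lambda$ all the intermediate coefficients $s_j$ are as divisible as the
reduced trace $s_1$.

\subsection{Differential operators on truncated polynomials}

\begin{lemma}\label{sums}
Let $f_1,\dots,f_n$ be nonzero polynomials in one variable over $\Fp$, of
degrees $m_1,\dots,m_n$, and suppose that $m=m_1+\dots+m_n\geq1$. If
$0<rm<q$, then the coefficient of $t^r$ in
\[
 \Phi(t)=\prod_{j\in\Fp^n}\bigl(1-f_1(j_1)\cdots f_n(j_n)\,t\bigr)
\]
is zero.
\end{lemma}

\begin{proof}
Let $[\,\cdot\,]\colon\Fp\to\Z_p$ be the Teichm\"uller lift. Replacing each
$f_i(j_i)$ by $[f_i(j_i)]$, we lift $\Phi$ to the polynomial
\[
 \exp\Bigl(-\sum_{r\geq1}\frac{P_r}{r}t^r\Bigr)\in\Z_p[t],\qquad\text{where}
 \quad P_r=\prod_{i=1}^n\ \sum_{j\in\Fp}[f_i(j)]^r .
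\]
Since $p^l/l!\in p\Z_p$ for all $l\geq1$, it suffices to prove that
$P_r/r\in p\Z_p$ whenever $0<rm<q$.

Write $r=p^sr'$ with $p\nmid r'$. Then $P_r=P_{r'}$. A polynomial of degree
less than $p-1$ sums to zero over $\Fp$, so the $i$-th factor of $P_{r'}$ is
divisible by $p$ unless $r'm_i\geq p-1$. Let $u$ be the number of indices with
$r'm_i\geq p-1$. Then $p^{n-u}$ divides $P_r$, and we must check that $n-u>s$.
From $u(p-1)p^s\leq rm<n(p-1)$ we get $up^s<n$. If $u\geq1$, then
$n-u>u(p^s-1)\geq s$. If $u=0$, then $p^s\leq rm<q<p^n$, so that $n>s$.
\end{proof}

We shall use Amitsur's formula \cite{Am}, in the form given by Reutenauer and
Sch\"utzenberger \cite{RS}. For square matrices $u_1,\dots,u_l$ of the same
size over a commutative ring, it is the identity of formal power series
\begin{equation}\label{amitsur}
 \det\bigl(1-t(u_1+\dots+u_l)\bigr)
 =\prod_w\det\bigl(1-t^{|w|}\,w(u_1,\dots,u_l)\bigr),
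\end{equation}
where $w$ runs through the Lyndon words on $l$ letters and $|w|\geq1$ is the
length of $w$.

\begin{lemma}\label{operators}
Let $R'$ be a commutative $\Fp$-algebra and let $h\in R'$. On the free module
$M=R'[X_1,\dots,X_n]/(X_1^p,\dots,X_n^p)$, consider the operators $X_i$ and
$Y_i=h\,\partial/\partial X_i$. If $z'$ is an $R'$-linear combination of
nonempty words in the $X_i$ and $Y_i$, then
\[
 \det(1-tz')\equiv1\pmod{h^q}.
\]
\end{lemma}

\begin{proof}
A product of nonempty words is a nonempty word. By \eqref{amitsur}, it is
therefore enough to treat a single word $w$. If, for some $i$, the letters
$X_i$ and $Y_i$ do not occur equally often in $w$, then $w$ shifts the degree
in $X_i$. It is then nilpotent, and its determinant can be computed over the
domain $\Fp[h]$ with $h$ an indeterminate; so $\det(1-tw)=1$.

Otherwise, let $m_i$ be the number of occurrences of $Y_i$, and put
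$m=\sum m_i\geq1$. The monomial $X_1^{j_1}\cdots X_n^{j_n}$ is an eigenvector
of $w$. Each occurrence of $Y_i$ contributes to its eigenvalue a factor
$h(j_i+\nu)$, where the integer $\nu$ depends only on the position of the
letter in $w$. So the eigenvalue is $h^mf_1(j_1)\cdots f_n(j_n)$, with $f_i$ a
monic polynomial of degree $m_i$ over $\Fp$. Hence $\det(1-tw)=\Phi(h^mt)$, and
Lemma~\ref{sums} gives the result.
\end{proof}

\subsection{The estimate}

\begin{proposition}\label{estimate}
For $z\in\Lambda$ and $0<j<N$ we have $v(s_j(z))\geq qe$. Moreover, the residue
of $\pi^{-qe}s_1(z)$ is $T(\overline z)$.
\end{proposition}

\begin{proof}
We first pass to a universal situation. Let
$R_0=\Z[Z]/(1+Z+\dots+Z^{p-1})$, and let $R$ be the polynomial ring over $R_0$
in indeterminates $h$, $A_i$, $B_i$ $(1\leq i\leq n)$ and $z_\mu$, where $\mu$
runs through the standard monomials. This is a normal domain. Let $\mathcal A$
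be the $R$-algebra of \S\ref{construction} with parameters $Z,h,A_i,B_i$, and
let $\mathbf z=\sum z_\mu\mu$. There is a homomorphism $R\to\cO$ with
$Z\mapsto\zeta$ and $h\mapsto\pi^e$ which specializes $(\mathcal A,\mathbf z)$
to $(\Lambda,z)$.

The determinant of the map
$\mathcal A\otimes\mathcal A^{\mathrm{op}}\to\End_R(\mathcal A)$ is nonzero,
because $D$ is central simple. So $\mathcal A$ becomes central simple over the
fraction field of $R$. Let $P$ be the reduced characteristic polynomial of
$\mathbf z$. Then $P^N$ is the characteristic polynomial of left multiplication
by $\mathbf z$, and $P$ has its coefficients in $R$ by normality. Over a field,
a polynomial has at most one monic $N$-th root. Hence $P$ specializes to the
reduced characteristic polynomial under every homomorphism from $R$ to a field
over which $\mathcal A$ becomes central simple.

Put $\overline R=R/(Z-1)=\Fp[h,A_i,B_i,z_\mu]$, and let $\mu_0$ be the monomial
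$\prod_ix_i^{p-1}y_i^{p-1}$. As $v(\zeta-1)>qe$, it suffices to show that, in
$\overline R$,
\begin{equation}\label{universal}
 s_j(\mathbf z)\in h^q\overline R\quad(0<j<N),\qquad
 s_1(\mathbf z)=(-1)^nh^qz_{\mu_0}.
\end{equation}
The algebra $\mathcal A$ becomes central simple over the fraction field of
$\overline R$, by Proposition~\ref{basic}(1) applied to
$\Fp(A_i,B_i,z_\mu)((h))$ with depth $1$. Let $R'$ be obtained from
$\overline R$ by adjoining $\alpha_i=A_i^{1/p}$ and $\beta_i=B_i^{1/p}$. As is
standard for Weyl algebras in characteristic $p$, the formulas
\[
 x_i\mapsto\alpha_i+X_i,\qquad y_i\mapsto\beta_i+Y_i
\]
define a representation of $\mathcal A$ on the module $M$ of
Lemma~\ref{operators}. This module has rank $N$, so the image of $P$ is the
characteristic polynomial of $\mathbf z$ on $M$.

Now $\mathbf z$ acts as $\gamma+z'$, with $\gamma\in R'$ and $z'$ as in
Lemma~\ref{operators}. Therefore
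\[
 P(t)\equiv(t-\gamma)^N=t^N-\gamma^N\pmod{h^qR'} .
\]
Since $h^qR'\cap\overline R=h^q\overline R$, this proves the first half of
\eqref{universal}. For the second half, consider one factor and let
$0\leq r,s<p$. The trace of $X^rY^s$ is zero if $r\neq s$. For $r=s$ it is
$h^r\sum_{j\in\Fp}j(j-1)\cdots(j-r+1)$, which is zero for $r<p-1$ and
$-h^{p-1}$ for $r=p-1$. So the trace of $(\alpha+X)^r(\beta+Y)^s$ is $-h^{p-1}$
if $r=s=p-1$, and zero otherwise. Multiplying over the $n$ factors completes
the proof.
\end{proof}

\subsection{Reduced norms of principal units}

For $m\geq1$, put $U_m=1+\pi^m\Lambda$ and define an additive map
$\nu_m\colon E\to k$ by
\[
 \nu_m(z)=
 \begin{cases}
  z^N&\text{if }m<c,\\
  z^N+T(z)&\text{if }m=c,\\
  T(z)&\text{if }m>c.
 \end{cases}
\]

\begin{corollary}\label{norms}
Let $m\geq1$ and $m'=\min\{Nm,\,m+qe\}$. For $z\in\Lambda$ we have
$\Nrd(1+\pi^mz)=1+\pi^{m'}u$ with $u\in\cO$ and
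$\overline u=\nu_m(\overline z)$. If $m>c$, then
$\Nrd(U_m)=1+\pi^{m+qe}\cO$.
\end{corollary}

\begin{proof}
In the sum $\sum_js_j(z)\pi^{mj}$, the terms with $1<j<N$ have value at least
$2m+qe>m'$. The terms with $j=1$ and $j=N$ are given by
Propositions~\ref{estimate} and~\ref{basic}(2), and $Nm-(m+qe)$ has the sign of
$m-c$. This proves the first assertion. For every $l>c$ the map $\nu_l=T$ is
onto. The second assertion follows by successive approximation, since $\Lambda$
is complete.
\end{proof}

\section{The congruence filtration}\label{sec3}

Put $S_m=\SL_1(D)\cap U_m$. Let $\sigma_m\colon U_m\to E$ be the homomorphism
$1+\pi^mz\mapsto\overline z$, whose kernel is $U_{m+1}$. Because $E$ is
commutative, $U_m/U_{m+1}$ is central in $\Lambda^\times/U_{m+1}$.

\subsection{Elements of reduced norm one}

\begin{proposition}\label{normone}
We have $\SL_1(D)=S_1$, and $\sigma_m(S_m)=\ker\nu_m$ for all $m\geq1$.
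\end{proposition}

\begin{proof}
An element $s$ of reduced norm $1$ is a unit, and $\overline s^N=1$ by
Proposition~\ref{basic}(2). So $\overline s=1$. The inclusion
$\sigma_m(S_m)\subset\ker\nu_m$ follows from Corollary~\ref{norms}. It is an
equality for $m<c$, where $\ker\nu_m=0$. Let $m\geq c$, and let $z\in\Lambda$
satisfy $\nu_m(\overline z)=0$. By the same corollary,
\[
 \Nrd(1+\pi^mz)\in1+\pi^{m+1+qe}\cO=\Nrd(U_{m+1}).
\]
Dividing $1+\pi^mz$ by a suitable element of $U_{m+1}$, we obtain $s\in S_m$
with $\sigma_m(s)=\overline z$.
\end{proof}

\subsection{Commutators}

\begin{proposition}\label{commutators}
We have $S_{e+1}\subset[D^\times,D^\times]\subset S_e$ and
$\sigma_e([D^\times,D^\times])=B$. Every element of $S_{e+1}$ is a product of
$2n$ commutators.
\end{proposition}

\begin{proof}
By \eqref{units}, every commutator is a commutator of units. For units $f,g$,
\begin{equation}\label{comm}
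 [f,g]=fgf^{-1}g^{-1}=1+(fg-gf)f^{-1}g^{-1}.
\end{equation}
This element lies in $S_e$, and $\sigma_e$ maps it to
$\{\overline f,\overline g\}/\overline f\overline g$. It remains to prove the
last assertion.

Let $s\in S_{e+1}$. We look for $u_1,\dots,u_{2n}\in U_1$ with
$s=\prod_j[g_j,u_j]$. Suppose that this equation holds modulo $U_m$ for some
$m\geq e+1$; for $m=e+1$ we may take all $u_j=1$. The element
$s'=(\prod_j[g_j,u_j])^{-1}s$ lies in $S_m$. As $m>e\geq c$, we have
$\sigma_m(s')\in\ker T$ by Proposition~\ref{normone}.
Proposition~\ref{basic}(3) yields $z_j\in\Lambda$ with
\[
 \sigma_m(s')=\sum_j\{\overline g_j,\overline z_j\}/\overline g_j .
\]
Put $w_j=1+\pi^{m-e}z_j\in U_{m-e}$. Since $\overline w_j=1$, formula
\eqref{comm} shows that $[g_j,w_j]$ lies in $U_m$ and has image
$\{\overline g_j,\overline z_j\}/\overline g_j$ under $\sigma_m$. Now
\[
 [g_j,u_jw_j]=[g_j,u_j]\cdot u_j[g_j,w_j]u_j^{-1},
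\]
and $U_m$ is central modulo $U_{m+1}$. Hence $s\equiv\prod_j[g_j,u_jw_j]$
modulo $U_{m+1}$. We replace $u_j$ by $u_jw_j$ and repeat. The corrections tend
to $1$, so the $u_j$ converge, and their limits solve the equation.
\end{proof}

\subsection{The quotients}

\begin{theorem}\label{filtration}
We have $C(D)=\SK_1^1(D)=\SK_1(D)$ and $\SK_1^{e+1}(D)=0$. The maps $\sigma_m$
induce isomorphisms
\[
 \SK_1^m(D)/\SK_1^{m+1}(D)\simeq\ker\nu_m\quad(1\leq m<e),\qquad
 \SK_1^e(D)\simeq(\ker\nu_e)/B .
\]
\end{theorem}

\begin{proof}
The first two assertions are contained in Propositions~\ref{normone}
and~\ref{commutators}. For $m<e$ the commutator subgroup lies in $S_{m+1}$, so
the $m$-th quotient is $S_m/S_{m+1}\simeq\ker\nu_m$. Finally,
$\SK_1^e(D)=S_e/[D^\times,D^\times]$ is the quotient of
$S_e/S_{e+1}\simeq\ker\nu_e$ by $B$.
\end{proof}

For $n\geq2$ we have $c<e$, and the theorem reads as \eqref{main}. For $n=1$ we
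have $c=e$, so the quotients with $m<e$ vanish, as Wang's theorem requires.

\begin{corollary}\label{large}
If $n\geq2$ and $e\geq4$, then $C(D)$ has a subquotient isomorphic to a
$k$-vector space of dimension $p^{2n}-1$.
\end{corollary}

\begin{proof}
Take $m=e-1$, which exceeds $2e/3\geq c$.
\end{proof}

\section{Relation with Platonov's results}\label{sec4}

We use three standard facts, for which see \cite[\S23]{Dr}. The group $\SK_1$
of a division algebra is killed by the index; it is the product of the groups
$\SK_1$ of the primary components; and it is zero when the index is prime.

\subsection{The range of the congruence theorem}

In this section, $F_0$ is a local field of residue characteristic $p$ which
contains an element $\zeta$ satisfying \eqref{zeta} for $e=4$ and the value of
$n$ under consideration. Both $\Fp((\pi))$ and all sufficiently ramified finite
extensions of $\Q_p(\mu_p)$ qualify.

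\begin{theorem}\label{indices}
Let $d=p^nd'$ with $p\nmid d'$.
\begin{enumerate}
\item If $n\leq1$, then $C(\Delta)=0$ for every central division algebra
$\Delta$ of index $d$ over a Henselian field of residue characteristic $p$.
\item If $n\geq2$, then for every infinite cardinal $\kappa$ there is a central
division algebra $\Delta$ of index $d$, over a complete discretely valued field
of residue characteristic $p$, with $|C(\Delta)|\geq\kappa$. The field may be
chosen of characteristic $0$ or of characteristic~$p$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By the facts just recalled, $d'$ kills $\SK_1(\Delta)$. Let $F$ be the
centre and let $s\in\SL_1(\Delta)\cap(1+M_\Delta)$. Hensel's lemma in $F(s)$
gives a principal unit $r$ with $r^{d'}=s$. Then $\Nrd(r)$ is both a principal
unit and a $d'$-th root of unity, so $\Nrd(r)=1$. Thus the class of $s$ is the
$d'$-th power of a class in $\SK_1(\Delta)$, and it is trivial.

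(2) Adjoin $\kappa$ indeterminates to $F_0$, and let $F$ be the completion for
the Gauss valuation. Choose the $a_i,b_i$ among the indeterminates, and form the
algebra $D$ of degree $p^n$ and depth $4$. By Corollary~\ref{large},
$|C(D)|\geq\kappa$. The unramified extension of degree $d'$ of $F_0$ gives an
unramified cyclic extension of degree $d'$ of $F$. The cyclic algebra
$\Delta'$ formed from it and $\pi$ is a division algebra. Since the degrees are
coprime, $\Delta=D\otimes_F\Delta'$ is a division algebra of index $d$.

The valuation of $\Delta$ extends that of $D$, so the map
$\SK_1(D)\to\SK_1(\Delta)$ sends $C(D)$ into $C(\Delta)$. The composite of
$K_1(D)\to K_1(\Delta)$ with the transfer $K_1(\Delta)\to K_1(D)$ is
multiplication by $d'^2$. It is injective on $\SK_1(D)$, which is killed by
$p^n$. Hence $C(D)$ embeds in $C(\Delta)$.
\end{proof}

\subsection{An application to weak approximation}

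Platonov's stability theorem \cite{Pl1} states that, for a central simple
algebra $A_0$ over any field $K$, the map
$\SK_1(A_0)\to\SK_1(A_0\otimes_KK(t))$ is an isomorphism. By contrast, the
quotients in \eqref{main} grow when $k$ is replaced by $k(t)$.

Take $n=2$ and $e=4$. Let $K_0$ be a global field which is dense in $F_0$ and
contains $\zeta$ and a uniformizer $\pi$. Let $K=K_0(a_1,b_1,a_2,b_2)$ be a
rational function field, and let $A_0$ be the $K$-algebra defined by
\eqref{relations}. Put $L=K(t)$ and $A=A_0\otimes_KL$, and give $K$ and $L$ the
Gauss valuation $v$.

\begin{theorem}\label{approx}
For every $r\geq1$, the closure of $\SL_r(A)$ in $\SL_r(A\otimes_LL_v)$ has
infinite index.
\end{theorem}

\begin{proof}
Put $D=A_0\otimes_KK_v$ and $\widetilde D=A_0\otimes_KL_v$.
Section~\ref{sec3} applies to both. If $k$ and $E$ are the residue fields of
$K_v$ and $D$, then those of $L_v$ and $\widetilde D$ are $k(t)$ and $E(t)$.
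Below, $U_m$, $S_m$ and $\sigma_m$ refer to $\widetilde D$.

The Dieudonn\'e determinant gives a surjective homomorphism
$\delta\colon\SL_r(\widetilde D)\to\SK_1(\widetilde D)$. Its kernel is open.
Indeed, a matrix in $\SL_r(\widetilde D)$ which is congruent to $1$ modulo
$\pi^{e+1}$ is reduced by elementary operations to a diagonal matrix with
entries in $U_{e+1}$. The product of these entries lies in $S_{e+1}$, and so
has trivial class by Proposition~\ref{commutators}.

Let $H$ be the image of $\SK_1(D)$ in $\SK_1(\widetilde D)$. The subgroup
$\delta^{-1}(H)$ is open, hence closed, and it contains $\SL_r(A)$ by the
stability theorem. It remains to see that $H$ has infinite index.

Since $c<3$ and $T$ vanishes on $k(t)$, Proposition~\ref{normone} provides for
each $\lambda\in k(t)$ an element $s_\lambda\in S_3$ with
$\sigma_3(s_\lambda)=\lambda$. Suppose that $s_\lambda$ and $s_{\lambda'}$ have
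the same class modulo $H$. The commutators of $\widetilde D$ lie in $U_4$, so
$s_\lambda s_{\lambda'}^{-1}\in sU_4$ for some $s\in\SL_1(D)$. Then
$s\in U_3\cap D$, and
\[
 \lambda-\lambda'=\sigma_3(s)\in E\cap k(t)=k .
\]
As $k(t)/k$ is infinite, so is the index of $H$.
\end{proof}

\end{document}
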